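# Polylogarithmic sparsity of integral points and a polynomial Hilbert irreducibility theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a variety over a number field whose fundamental group has a large linear representation has $O((\log B)^\kappa)$ integral points of height at most $B$. The best previous bound was $O(B^\varepsilon)$, and a power of $\log B$ is optimal in this generality. We also prove a Hilbert irreducibility theorem for arbitrary $\ell$-adic local systems, with bounds polynomial in the degree and the logarithmic height of the points. Both results follow from one uniform estimate for algebraic points on étale covers of large degree.

## 1. Introduction

### 1.1. Integral points

Let $X$ be a geometrically irreducible quasi-projective variety over a number field $K\subset\mathbb C$, with a fixed projective embedding. Let $\mathcal X$ be a separated model of finite type over the ring $\mathcal O_{K,S}$ of $S$-integers. Let
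$$\rho:\pi_1(X(\mathbb C))\to \mathrm{GL}_r(\mathbb F)$$
be a representation over any field $\mathbb F$. An irreducible closed subvariety $Z\subset X_{\overline{\mathbb Q}}$ has *finite monodromy* if $\rho(\pi_1(Z^{\rm reg}(\mathbb C)))$ is finite. We call $\rho$ *large* if only points have finite monodromy.

The best previous general results are the following.

* Ellenberg, Lawrence and Venkatesh [ELV] proved that there are $O_\varepsilon(B^\varepsilon)$ integral points of multiplicative height at most $B$ when $X$ carries a geometric variation of Hodge structure with quasi-finite period map. They asked for a more precise bound [ELV, §1.1].
* Brunebarbe and Maculan [BM] obtained the same bound for varieties with large étale fundamental group. Chiu [C1] obtained it in mixed Hodge settings.
* Chiu [C2] recently showed that the rational points of bounded height on a smooth proper variety lie on polylogarithmically many proper subvarieties, *provided* a tower of covers satisfies a height comparison and a bound on its number of twists. He verified these hypotheses for abelian varieties. He records the expectation that Shimura varieties have at most polylogarithmically many integral points.

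We prove the polylogarithmic bound unconditionally.

**Theorem 1.** *There are constants $C,\kappa$ such that, for all $B\ge3$, the points of $\mathcal X(\mathcal O_{K,S})$ of height at most $B$ lie on subvarieties with finite monodromy whose degrees sum to at most $C(\log B)^\kappa$. In particular, if $\rho$ is large, then*
$$\#\{x\in\mathcal X(\mathcal O_{K,S}) : H(x)\le B\}\le C(\log B)^{\kappa}.$$

This applies to all pure and mixed Shimura varieties of neat level. More generally, it applies to varieties with an admissible graded-polarizable variation of mixed Hodge structure whose period map has discrete fibres, since these carry large representations [BM, §1.2]. Tori and abelian varieties show that a power of $\log B$ is necessary, and that $\kappa$ must in general depend on $K$ and $S$. In the setting of [ELV], Corollary 4 removes that dependence.

### 1.2. Specialization of $\ell$-adic representations

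Unless a base field is specified, a *variety* now means an integral quasi-projective $\mathbb Q$-scheme with a fixed embedding. It need not be geometrically irreducible, so varieties over number fields are included. Let $h$ be the absolute logarithmic Weil height, and put
$$X(T)=\{x\in X(\overline{\mathbb Q}) : [\mathbb Q(x):\mathbb Q]\le T,\ h(x)\le T\}.$$

Let $\rho:\pi_1^{\text{ét}}(X)\to \mathrm{GL}_r(\mathbb Z_\ell)$ be continuous. For a subvariety $Z$, let $G_Z$ be the image of $\pi_1^{\text{ét}}(Z^{\rm reg})$. A point $x\in Z^{\rm reg}(\overline{\mathbb Q})$ gives a representation $\rho_x$ of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q(x))$ with image $G_x\subset G_Z$, defined up to conjugacy.

Serre [Se, §10.6] showed that the rational points with $G_x$ not open in $G_X$ form a thin set. On curves, under a perfectness hypothesis on the monodromy, Cadoret and Tamagawa [CT] proved that only finitely many such points have any given degree. Masser [Ma] proved bounds polynomial in degree and height for the specialization of endomorphism rings of abelian varieties. We obtain bounds of Masser's type for every $\rho$.

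**Theorem 2.** *Let $X$ be a variety of dimension $n$. There are $\kappa=\kappa(n,r)$ and $C=C(X,\ell,r)$ with the following property. For every $\rho$ and every $T\ge2$, there is a family of closed subvarieties of $X$, of total degree at most $CT^\kappa$, such that each $x\in X(T)$ is a smooth point of a member $Z$ with*
$$[G_Z:G_x]\le CT^\kappa .$$
*In particular, the points of $X^{\rm reg}(T)$ with $[G_X:G_x]>CT^\kappa$ lie on a hypersurface of degree at most $CT^\kappa$ not containing $X$.*

Polynomial growth is necessary, as the roots of unity show for the Kummer local system on $\mathbb G_m$.

Write $x\sim x'$ if $\rho_x$ and $\rho_{x'}$ have the same trace on some open subgroup of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. For the Tate module of a family of abelian varieties, this means that the fibres are geometrically isogenous.

**Theorem 3.** *There are $\kappa=\kappa(n,r)$ and $C=C(X,\ell,r)$ such that, for $T\geq 2$, the points of $X(T)$ in any one class for $\sim$ lie on irreducible subvarieties of $X_{\overline{\mathbb Q}}$, of total degree at most $CT^\kappa$, each with virtually unipotent geometric monodromy.*

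**Corollary 4.** *Let $X,\mathcal X$ be as in §1.1. Let $\pi:\mathcal Y\to X$ be smooth and projective, and let $r$ be the rank of $R^i\pi_*\mathbb Q$. The points of $\mathcal X(\mathcal O_{K,S})$ of height at most $B$ lie on $O((\log B)^\kappa)$ irreducible subvarieties on which the period map is constant. Here $\kappa$ depends only on $\dim X$ and $r$.*

*In particular, let $n\ge2$, $d\ge3$ and $(n,d)\neq(3,3)$. The smooth hypersurfaces of degree $d$ in $\mathbb P^n$ defined by an $S$-integral form of height at most $B$ with $S$-unit discriminant fall into $O((\log B)^{\kappa(n,d)})$ projective equivalence classes over $\overline{\mathbb Q}$.*

**Corollary 5.** *Let $\mathcal Y\to X$ be smooth and projective with geometrically connected fibres, and let $X$ be smooth. The points of $X(T)$ where the geometric Picard number exceeds its generic value lie on a hypersurface of degree $O(T^\kappa)$ not containing $X$. If $X$ is open in $\mathbb A^n_{\mathbb Q}$, there are $O(B^{n-1}(\log B)^\kappa)$ such points in $\mathbb Z^n\cap[-B,B]^n$.*

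This jumping locus was known to be sparse in the sense of Hilbert irreducibility, by André's theorem [An], [MP, Theorem 8.3].

**Scope.** Theorem 1 does not cover every large étale fundamental group. Its proof needs the image of $\rho$ to have a finite-index subgroup that is residually a finite $\ell$-group for some prime $\ell$.

As reported in [U], Alpöge announced a joint proof of Vojta's conjecture on 7 December 2026. I have not seen a proof, and nothing here uses it. That conjecture would give finiteness in Corollary 4, and in those cases of Theorem 1 where every subvariety is of log general type. Theorems 2 and 3 and Corollary 5 are of a different kind. They concern sets that can be Zariski dense, and their bounds are polynomial in the degree of the points, a dependence that Vojta's conjecture leaves unspecified.

### 1.3. The method

Ellenberg, Elsholtz, Hall and Kowalski [EEHK] bound the exceptional fibres of a family in two ways. The first lifts each exceptional parameter to the cover attached to a subgroup of the monodromy group, and applies Faltings's theorem there. The second uses the larger sieve, and gives a bound that is only polylogarithmic but is uniform.

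We keep their lifting argument, and replace Faltings's theorem by an estimate with the uniformity of their sieve bound. Like the larger sieve, it plays the local closeness of points against the product formula. The closeness is now archimedean, and is measured on the cover.

**Theorem 6.** *For each $m$ there is $c=c(m)\geq 1$ with the following property. Let $T\ge2$, and let $Z\subset\mathbb A^m_{\mathbb Q}$ be a closed subvariety of positive dimension and degree at most $T$.*

*(a) The singular locus of $Z$ lies on a hypersurface of degree at most $2T^2$ not containing $Z$.*

*(b) Let $f:Y\to Z^{\rm reg}$ be a connected finite étale cover of degree $N\ge T^c$. Then the set*
$$\Sigma(f,T)=\{f(y): y\in Y(\overline{\mathbb Q}),\ [\mathbb Q(y):\mathbb Q]\le T,\ h(f(y))\le T\}$$
*lies on a hypersurface of degree at most $N^5$ not containing $Z$.*

Nothing is assumed about the height or reduction of $Y$ or $Z$, so no height comparison on twists is needed. For each subvariety separately, we then choose covers whose degree is a fixed power of $T$. Pro-$\ell$ groups supply such covers, and only polynomially many are required.

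Several ingredients have precedents. The induction on dimension is that of [ELV]. Covers of polylogarithmic degree appear in [C2], which also suggests pro-$p$ groups for counting twists. Lemma 3.1 is an elementary relative of the cell decompositions of [BN], and Lemma 3.2 is a form of the Dwork–Robba estimates [DR]. The auxiliary function follows Waldschmidt [W2], and the height dichotomy in §4 is Heath-Brown's [HB].

## 2. Conventions and standard facts

Fix $\overline{\mathbb Q}\subset\mathbb C$. On $\mathbb C^k$ we use the maximum norm, put $\langle u\rangle=1+|u|$, and let $\mathbb D^k$ be the open unit polydisc. A hypersurface is the zero set, possibly empty, of a nonzero polynomial over $\mathbb Q$. The polynomials of bounded degree vanishing on a Galois-stable set of algebraic points form a vector space defined over $\mathbb Q$.

We always have $T\ge2$. In §§2–4, an exponent $O(1)$ depends only on the ambient dimension. An integer polynomial has *size at most $T$* if its degree is at most $T$ and the absolute values of its coefficients sum to at most $e^T$. Its factors and its discriminants then have size $T^{O(1)}$.

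**(2.1) Liouville's inequality.** If $u\in\mathbb A^k(T)$, every conjugate of $u$ has norm at most $e^{T^2}$, and $qu$ is integral for some positive integer $q\le e^{kT^2}$.

Suppose $\xi\ne0$ has degree at most $T$, all its conjugates are bounded by $M\ge1$, and $Q\xi$ is integral for a positive integer $Q$. Taking the norm gives $|\xi|\ge(QM)^{-T}$. In particular, if $F$ has size at most $T$ and $u\in \mathbb A^k(T)$, then $F(u)=0$ or $|F(u)|\ge\exp(-T^{O(1)})$.

**(2.2) The Waldschmidt–Skoda inequality** ([W1, §7.5]; see also [ELS]). Suppose a nonzero polynomial of degree at most $\delta$ vanishes to order at least $t\ge1$ at each point of a finite set $\Sigma\subset\mathbb C^k$. Then some nonzero polynomial of degree at most $k\delta/t$ vanishes on $\Sigma$.

**(2.3) Changing models.** For a fixed morphism $g$ of varieties we have $h(g(x))\ll h(x)+1$ and $\deg\overline{g(Z)}\ll\deg Z$. If $g$ is finite, then also $h(x)\ll h(g(x))+1$.

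Every variety of dimension at most $n$ is a finite union of locally closed *strata*, each isomorphic to a closed subvariety of $\mathbb A_{\mathbb Q}^{n+2}$. Indeed, a dense open subset is isomorphic to a principal open subset of a hypersurface, and one inducts on the complement.

## 3. Covers of open subsets of affine space

### 3.1. Charts

**Lemma 3.1.** *Let $0\ne F\in\mathbb Z[u_1,\dots,u_k]$ have size at most $T$. There are a nonzero $F^*\in\mathbb Z[u]$ of degree $T^{O(1)}$ and $T^{O(1)}$ holomorphic maps $\psi:\mathbb D^k\to\{F\ne0\}$ satisfying*
$$|\psi|\le\exp(T^{O(1)}),\qquad|\det\psi'|\ge\exp(-T^{O(1)}),$$
*such that every $u\in\mathbb A^k(T)$ with $F^*(u)\ne0$ lies in some $\psi(\frac12\mathbb D^k)$.*

*Proof.* We induct on $k$, the case $k=0$ being trivial. Write $u=(u',u_k)$.

Multiply $F$ by $u_k$. Make a substitution $u_i\mapsto u_i+b_iu_k$ for $i<k$, with suitable integers $0\le b_i\le T+1$, and pass to the squarefree part. These operations replace $T$ by $T^{O(1)}$. So we may assume that $F$ is squarefree and has positive degree and constant leading coefficient in $u_k$.

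Let $F_1(u')\ne0$ be the discriminant of $F$ in $u_k$. By induction we obtain $F_1^*$ and charts $\varphi:\mathbb D^{k-1}\to\{F_1\ne0\}$. Put $F^*=FF_1^*$. For each $\varphi$, the roots of $F(\varphi(z),\cdot)$ are holomorphic functions $\alpha_i(z)$ on $\mathbb D^{k-1}$. They are everywhere distinct and are bounded by $\exp(T^{O(1)})$. Put $g_{ij}=\alpha_i-\alpha_j$ for $i\ne j$.

For each $u\in\mathbb A^k(T)$ with $F^*(u)\ne0$, choose $\varphi$ and $z$ with $u'=\varphi(z)$ and $|z|<1/2$. Apply (2.1) to $F_1(u')$ and $F(u)$, and factor these numbers in terms of the roots. We obtain $1\le H=T^{O(1)}$, independent of $u$, with
$$\sup|g_{ij}|\le e^H,\qquad |g_{ij}(z)|\ge e^{-H},\qquad e^{-H}\le|u_k-\alpha_i(z)|\le e^H .$$
The function $\log(g_{ij}/g_{ij}(z))$ vanishes at $z$ and has real part at most $2H$. Put $\delta=1/(100H)$. The Borel–Carathéodory inequality, on discs of radius $1/2$ about $z$, gives
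$$|g_{ij}(z+\delta w')/g_{ij}(z)-1|\le 1/10\qquad(|w'|<1).\tag{3.1}$$

Put $b_j=u_k-\alpha_j(z)$, and choose $i$ with $|b_i|$ minimal. Define
$$\psi_u(w',w_k)=\bigl(\varphi(z+\delta w'),\ \alpha_i(z+\delta w')+b_i(1+w_k/2)\bigr).$$
The last coordinate is different from $\alpha_i(z+\delta w')$. For $j\ne i$ we have $g_{ij}(z)=b_j-b_i$, so $|g_{ij}(z)|\le2|b_j|$. By (3.1), the last coordinate minus $\alpha_j(z+\delta w')$ is within $(\frac15+\frac12)|b_j|$ of $b_j$, and hence is nonzero. Thus $\psi_u$ avoids $F=0$. Its Jacobian determinant is $\delta^{k-1}(b_i/2)\det\varphi'$, so it satisfies both required bounds.

Partition $\frac12\mathbb D^{k-1}$ into $T^{O(1)}$ sets of diameter less than $\delta/2$. Partition the annulus $e^{-H}\le|b|\le e^H$ into $O(H)$ sets on each of which $|\tilde b/b-1|<1/4$. Classify the points $u$ by $\varphi$, by $i$, and by the parts containing $z$ and $b_i$. There are $T^{O(1)}$ classes.

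If $\tilde u$ is in the class of $u$, then
$$\tilde u=\psi_u\bigl((\tilde z-z)/\delta,\ 2(\tilde b_i/b_i-1)\bigr)\in\psi_u(\tfrac12\mathbb D^k).$$
So one chart for each nonempty class suffices. ∎

### 3.2. Derivatives

Let $F\neq0$ have size at most $T$, and put $U=\operatorname{Spec}\mathbb Q[u,1/F]$. Let $f:Y\to U$ be a connected finite étale cover of degree $N$. Let $R\subset\mathcal O(Y)$ be the integral closure of $\mathbb Z[u]$ in $\mathbb Q(Y)$. The operators $D_\beta=\partial^\beta/\beta!$ in the variables $u$ act on $\mathcal O(Y)$.

For $s\in\mathcal O(Y)$ and $b\geq 0$, put
$$\|s\|_b=\sup_{y\in Y(\mathbb C)}|s(y)|\,\langle f(y)\rangle^{-b}.$$
Let $w^N+c_1w^{N-1}+\dots+c_N$ be the characteristic polynomial of $s$ over $\mathbb Q[u,1/F]$. If $\|s\|_b<\infty$, the Riemann extension theorem and Liouville's theorem give
$$c_i\in\mathbb Q[u],\qquad\deg c_i\le ib.\tag{3.2}$$
Also, $s\in R$ if and only if every $c_i$ lies in $\mathbb Z[u]$.

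Put $\Lambda=\operatorname{lcm}(1,\dots,N)^2$, so that $\Lambda\le e^{3N}$.

**Lemma 3.2.** *Let $s\in R$ with $\|s\|_b<\infty$, and let $t=|\beta|$. Then $s_\beta=(\Lambda F)^tD_\beta s$ lies in $R$, and*
$$\|s_\beta\|_{b+tT}\le2^b(\Lambda e^T)^t\|s\|_b .$$

*Proof.* For $|z|\le1$ we have $|F(u+z)-F(u)|\le|z|e^T\langle u\rangle^T$. Hence the cover splits over the open polydisc about $u$ of radius $|F(u)|e^{-T}\langle u\rangle^{-T}\le1$. Cauchy's estimate on this polydisc gives the norm bound.

By (3.2), the characteristic polynomial of $s_\beta$ has coefficients in $\mathbb Q[u]$. It remains to prove that they are $p$-integral for each prime $p$. Let $E$ be the completion of $\mathbb Q(u)$ for the $p$-adic Gauss absolute value, and let $\Omega$ be an algebraic closure of $E$. The derivations $\partial_i$ extend to $E$ by continuity, and then uniquely to $\Omega$. Since $|F|\le1$, it suffices to show that
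$$|D_\beta g|\le|\Lambda|^{-|\beta|}\tag{3.3}$$
for each conjugate $g\in\Omega$ of $s$.

The Taylor map $\tau(g)=\sum_\beta (D_\beta g)z^\beta$ is a ring homomorphism $\Omega\to\Omega[[z]]$. For $0<\eta\le1$, let $\Omega_\eta$ be the ring of those $g$ for which $\tau(g)$ converges on $|z|<\eta$. For $\eta'<\eta$, the Gauss norm $|\sum a_\beta z^\beta|_{\eta'}=\max|a_\beta|\eta'^{\,|\beta|}$ is multiplicative on such series.

*Tame extensions.* We have $|D_\beta g|\le|g|$ for polynomials, hence for their quotients, and hence on $E$. So $\Omega_\eta$ contains $E$, and is therefore a field.

Suppose $\xi$ is a root of a monic $Q\in\mathcal O_E[w]$ and $Q'(\xi)$ is a unit. By $z$-adic Hensel lifting, $\tau(\xi)$ has integral coefficients. Thus $\Omega_1$ contains the maximal unramified extension of $E$. It also contains all roots of $p$ and all roots of unity, because the derivations kill them. So $\Omega_1$ contains the maximal tamely ramified extension of $E$, and $\mathrm{Gal}(\Omega/\Omega_1)$ is a pro-$p$ group.

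*Extracting a $p$-th root.* Let $0\ne g\in\Omega_\eta$ and put $\phi=\tau(g)/g$. Both $\phi$ and $\phi^{-1}$ converge on $|z|<\eta$ and have constant term $1$. Multiplicativity forces $|\phi|_{\eta'}=1$ for all $\eta'<\eta$. It follows that $|\phi-1|_{\eta'}\le\eta'/\eta$. The binomial series $(1+v)^{1/p}$ converges for $|v|<p^{-p/(p-1)}$, and in particular for $|v|<p^{-2}$. Hence $g^{1/p}\in\Omega_{\eta/p^2}$.

*Conclusion.* Let $g$ be a conjugate of $s$. The extension $\Omega_1(g)/\Omega_1$ has degree $p^j\le N$. It is a tower of $j$ cyclic extensions of degree $p$, each obtained by extracting a $p$-th root. Therefore $g\in\Omega_\eta$ with $\eta=p^{-2j}\ge|\Lambda|$.

The series $\tau(g)$ satisfies a monic equation over $\mathbb Z[u,z]$. So $|\tau(g)|_{\eta'}\le1$ for all $\eta'<\eta$, which gives (3.3). ∎

### 3.3. The auxiliary function

**Proposition 3.3.** *Let $k\ge1$. There is $c_1=c_1(k)\geq1$ such that, in the setting of §3.2, if $N\ge T^{c_1}$ then $\Sigma(f,T)$ lies on a hypersurface of degree at most $N^4$.*

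*Proof.* Call $y\in Y(\overline{\mathbb Q})$ *small* if $[\mathbb Q(y):\mathbb Q]\le T$ and $h(f(y))\le T$.

Choose $\theta\in R$ generating $\mathbb Q(Y)$ over $\mathbb Q(u)$. Then $\|\theta\|_b<\infty$ for some $b$. Let $a$ be an integer, sufficiently large in terms of all the data, including $\theta$. It will cancel from the final bound, which is why the size of $\theta$ does not matter. Consider functions
$$s=\sum_{|\mu|\le a}\ \sum_{0\le j<N}c_{\mu j}\,u^\mu\theta^j,\qquad c_{\mu j}\in\mathbb Z,\quad|c_{\mu j}|\le e^a.\tag{3.4}$$
The monomials here are linearly independent over $\mathbb Q$, and there are at least $Na^k/k!$ of them. For large $a$, every such $s$ satisfies $\|s\|_{2a}\le e^{2a}$.

**Step 1: a lower bound.** There is $H_1=T^{O(1)}$, independent of $Y,N,\theta,a$, such that for small $y$ and $|\beta|\le a/N$,
$$D_\beta s(y)=0\quad\text{or}\quad|D_\beta s(y)|\ge e^{-H_1a}.\tag{3.5}$$

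To see this, put $t=|\beta|$. Since $N\ge T$, we have $tT\le a$ and $\Lambda^t\le e^{3a}$. Lemma 3.2 gives $s_\beta\in R$ and $\|s_\beta\|_{3a}\le e^{8a}$.

Let $q\le e^{kT^2}$ be a denominator of $f(y)$. By (3.2), $q^{3a}s_\beta(y)$ is an algebraic integer. The number $s_\beta(y)$ has degree at most $T$, and its conjugates are bounded by $e^{8a}(1+e^{T^2})^{3a}$. By (2.1), it is zero or has absolute value at least $\exp(-aT^{O(1)})$. Finally, $|\Lambda F(f(y))|^t\le\exp(aT^{O(1)})$. This proves (3.5).

**Step 2: a function that is small on one sheet.** Take the charts of Lemma 3.1. By Cauchy's estimates and Cramer's rule, there is $1\le H=T^{O(1)}$ such that each chart satisfies $\langle\psi\rangle\le e^H$ on $\mathbb D^k$, and $\psi'(z)^{-1}$ has operator norm at most $e^H$ for $|z|<1/2$.

Put $\lambda=\lceil3H+H_1\rceil+1$. Choose $c_1$ so that $N\ge T^{c_1}$ implies
$$N>7\cdot10^k\,k!\,\lambda^{k+1}.\tag{3.6}$$
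Fix a chart $\psi$ and one of its $N$ lifts $\tilde\psi:\mathbb D^k\to Y(\mathbb C)$. For large $a$, every function (3.4) satisfies $|s\circ\tilde\psi|\le e^{3Ha}\le e^{\lambda a}$.

Put $J=10\lambda a$. The function $s\circ\tilde\psi$ has at most $J^k$ Taylor coefficients of degree less than $J$. Each lies in the disc of radius $e^{\lambda a}$. Divide this disc into at most $e^{7\lambda a}$ sets of diameter at most $e^{-2\lambda a}$.

There are at least $\exp(Na^{k+1}/k!)$ integer coefficient vectors with entries in $[0,e^a]$. By (3.6), this exceeds $\exp(7\lambda aJ^k)$. So two vectors give Taylor coefficients lying in the same sets. Their difference is a nonzero $s$ of the form (3.4).

Each homogeneous part of $s\circ\tilde\psi$ is bounded by $e^{\lambda a}$ on $\mathbb D^k$. Since $10\log(4/3)>2$, for large $a$ and $|z|\le3/4$ we get
$$|s(\tilde\psi(z))|\le J^ke^{-2\lambda a}+4e^{\lambda a}(3/4)^J\le e^{-\lambda a}.\tag{3.7}$$

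**Step 3: vanishing.** Let $y=\tilde\psi(z_0)$ be small, with $|z_0|<1/2$. Let $t$ be the order of vanishing of $s$ at $y$, and suppose $t\le a/N$.

Put $P(v)=\sum_{|\beta|=t}D_\beta s(y)v^\beta$. The leading form of $s\circ\tilde\psi$ at $z_0$ is $P\circ\psi'(z_0)$. By (3.7), this form is bounded by $4^te^{-\lambda a}$ on $\mathbb D^k$. Hence each coefficient of $P$ has absolute value at most
$$(4e^H)^te^{-\lambda a}<e^{-H_1a}.$$
By (3.5) we get $P=0$, a contradiction. Thus $t>a/N$.

**Step 4: taking the norm.** The norm of $s$ to $\mathbb Q(u)$ is nonzero. By (3.2), it is a polynomial of degree at most $2aN$. Locally it is the product of the $N$ holomorphic branches of $s$. So it vanishes to order greater than $a/N$ at $f(y)$, for every small $y\in\tilde\psi(\frac12\mathbb D^k)$.

These points are finite in number by Northcott's theorem. By (2.2), a nonzero polynomial of degree at most $2kN^2$ vanishes at all of them.

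Multiply these polynomials over the $T^{O(1)}N$ pairs $(\psi,\tilde\psi)$, and multiply by $F^*$. The product vanishes on $\Sigma(f,T)$. Its degree is at most $T^{O(1)}N^3$, which is at most $N^4$ after enlarging $c_1$. Since $\Sigma(f,T)$ is Galois-stable, there is such a polynomial over $\mathbb Q$. ∎

## 4. Proof of Theorem 6

Let $k=\dim Z$ and $D=\deg Z$.

**Projection.** Choose linear forms $u_1,\dots,u_k$, with integer coefficients in $[0,D]$, having no common zero on the part of $\overline Z$ at infinity. This is possible because the Chow form of that part is nonzero and has degree at most $D$ in each variable. The map $u:Z\to\mathbb A^k$ is then finite and surjective, of degree at most $D$.

Choose a linear form $w$, with integer coefficients in $[0,D^2]$, that separates the points of the geometric generic fibre. Then $(u,w)$ maps $Z$ finitely and birationally onto a hypersurface $Z'=\{\Phi=0\}\subset\mathbb A^{k+1}$. Here $\Phi\in\mathbb Q[u,w]$ is irreducible, monic in $w$, and of degree at most $D$.

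Let $F_0(u)$ be the discriminant of $\Phi$ in $w$. It is nonzero and has degree at most $2T^2$. Over $U=\{F_0\ne0\}$, the scheme $Z'$ is finite étale, and hence normal. Therefore $Z_U\cong Z'_U$, and $Z_U\subset Z^{\rm reg}$. This proves (a).

**The height dichotomy.** Let $\Sigma'\subset Z'(\overline{\mathbb Q})$ be the image of $\Sigma(f,T)$. It is Galois-stable, and its points have height $T^{O(1)}$. Let $V$ be the space of polynomials of degree at most $\deg\Phi$ that vanish on $\Sigma'$. It contains $\Phi$.

If $\dim V\ge2$, some rational element of $V$ is not divisible by $\Phi$. Its pullback to $\mathbb A^m$ proves (b).

If $\dim V=1$, Cramer's rule expresses the coefficients of $\Phi$, up to a common scalar, as minors of order at most $(D+1)^{k+1}$ of a matrix of monomials evaluated at points of $\Sigma'$. So $\Phi$ has projective height $T^{O(1)}$. Consequently some nonzero integer multiple $F\in\mathbb Z[u]$ of $F_0$ has size $T^{O(1)}$.

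The composite $f^{-1}(Z_U)\to U$ is a connected finite étale cover of degree between $N$ and $TN$. For $c$ large enough, Proposition 3.3 applies to it with $T^{O(1)}$ in place of $T$. It gives a nonzero $Q\in\mathbb Q[u]$ of degree at most $(TN)^4$.

The pullback of $FQ$ vanishes on $\Sigma(f,T)$ but not on $Z$. Its degree is at most $2T^2+(TN)^4\le N^5$ when $c$ is large. ∎

We will iterate Theorem 6 with the following lemma. For a subvariety $Z$, put $T_Z=\max(T,\deg Z)$.

**Lemma 4.1.** *Let $X\subset\mathbb A^m_{\mathbb Q}$ be a closed subvariety of degree at most $T$, and let $b\ge1$. For each positive-dimensional closed subvariety $Z\subset X$, let $H_Z$ be a hypersurface of degree at most $T_Z^b$ not containing $Z$. Put $H_Z=\emptyset$ if $\dim Z=0$. Then $X$ is covered by the sets $Z\setminus H_Z$, for $Z$ in a family of total degree at most $(m+1)T^{(b+1)^m}$.*

*Proof.* Put $\mathcal Z_0=\{X\}$. Let $\mathcal Z_{i+1}$ consist of the irreducible components of the sets $Z\cap H_Z$ for $Z\in\mathcal Z_i$. By Bézout's theorem and induction, $\mathcal Z_i$ has total degree at most $T^{(b+1)^i}$. The dimension drops at each step, so $\mathcal Z_0\cup\dots\cup\mathcal Z_m$ is the required family. ∎

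## 5. Proof of Theorem 1

We may enlarge $K$ and $S$ freely, since this only adds integral points. We may also change the model, since any two models agree after enlarging $S$. Finiteness of monodromy is unchanged on passing to a dense open subset or a finite étale cover of a smooth variety.

**Step 1: reductions.** We may assume that $X$ is smooth. Indeed, the integral points on the singular locus are handled by induction on the dimension. The others lift to integral points of a projective resolution $\widetilde X\to X$ that is an isomorphism over $X^{\rm reg}$. A subvariety containing such a lift maps birationally onto its image. Heights and degrees are controlled by (2.3).

The entries of the matrices in the image of $\rho$ lie in a finitely generated domain $A\subset\mathbb F$. Choose a maximal ideal $\mathfrak m\subset A$. Its residue field is finite, of some characteristic $\ell$. The matrices congruent to $1$ modulo $\mathfrak m$ form a finite $\ell$-group modulo each $\mathfrak m^j$, and $\bigcap_j\mathfrak m^j=0$. Thus, on a connected finite étale cover $X'\to X$, the image of $\rho$ is residually a finite $\ell$-group.

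By the theorems of Chevalley–Weil and Hermite, all our integral points lift to integral points of $X'$ over a single number field. Using (2.3), we replace $X$ by $X'$.

Let $\Delta$ be the pro-$\ell$ completion of $\pi_1(X(\mathbb C))$. The kernel of $\pi_1(X(\mathbb C))\to\Delta$ now lies in $\ker\rho$. Therefore:

$(*)$ If $Z$ has infinite monodromy, then $\pi_1(Z^{\rm reg}(\mathbb C))$ has infinite image in $\Delta$.

**Step 2: an arithmetic pro-$\ell$ group.** Put $\mathcal O=\mathcal O_{K,S}$. After enlarging $K$ and $S$, we may assume the following:

* $\ell$ is invertible in $\mathcal O$, and $\mathcal X$ has an $\mathcal O$-point;
* $\mathcal X$ is the complement of a relative normal crossings divisor in a smooth projective $\mathcal O$-scheme with geometrically connected fibres;
* $\mathrm{Gal}(\overline{\mathbb Q}/K)$ acts trivially on $H^1(X_{\overline{\mathbb Q}},\mathbb F_\ell)$.

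Under the first two conditions, the pro-$\ell$ homotopy exact sequence [SGA1, XIII, 4.3–4.4] gives a quotient $\Delta\rtimes\pi_1^{\text{ét}}(\operatorname{Spec}\mathcal O)$ of $\pi_1^{\text{ét}}(\mathcal X)$. The geometric fundamental group maps onto $\Delta$ by the natural map.

The automorphisms of a finitely generated pro-$\ell$ group that act trivially on its Frattini quotient form a pro-$\ell$ group [DDMS, Chapter 5]. By the third condition, the action on $\Delta$ therefore factors through the maximal pro-$\ell$ quotient $\mathfrak G$ of $\pi_1^{\text{ét}}(\operatorname{Spec}\mathcal O)$. We obtain a pro-$\ell$ quotient
$$P=\Delta\rtimes\mathfrak G$$
of $\pi_1^{\text{ét}}(\mathcal X)$.

By Hermite's theorem, $\mathfrak G$ has only finitely many open subgroups of index $\ell$. So it is topologically generated by finitely many elements $g_1,\dots,g_\nu$.

**Step 3: few covers suffice.** Regard $X$ as a $\mathbb Q$-scheme, and fix one of its strata $X_0\subset\mathbb A^m_{\mathbb Q}$ from (2.3). Let $\mathcal A$ be the set of points of $\mathcal X(\mathcal O)$ of height at most $B$ that lie on $X_0$. Choose $T=O(\log B)$ such that $\mathcal A\subset X_0(T)$ and $T\ge\max(\ell,\deg X_0)$.

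Let $Z\subset X_0$ be a positive-dimensional closed subvariety whose smooth locus meets $\mathcal A$. It has a smooth $K$-point, so it is geometrically irreducible over $K$. Suppose that it has infinite monodromy.

Let $P_Z$ be the image of $\pi_1^{\text{ét}}(Z^{\rm reg})$ in $P$, and put $\Delta_Z=P_Z\cap\Delta$. By $(*)$, the group $\Delta_Z$ is infinite. With $c$ as in Theorem 6, choose $j$ such that
$$T_Z^c\le\ell^j\le T_Z^{c+1}.$$
There is an open subgroup $\Delta'\subset\Delta_Z$, normal in $P_Z$, of index exactly $\ell^j$ in $\Delta_Z$. To find it, take a finite quotient of $P_Z$ in which the image of $\Delta_Z$ has order at least $\ell^j$. Then take a chief series through that image; all its factors have order $\ell$.

Let $x\in\mathcal A\cap Z^{\rm reg}$. Since $x$ extends to an $\mathcal O$-point of $\mathcal X$, the associated map $\mathrm{Gal}(\overline{\mathbb Q}/K)\to P_Z$ is unramified outside $S$. Since $P_Z$ is pro-$\ell$, this map factors through $\mathfrak G$. Its image $P_x$ thus projects isomorphically onto $\mathfrak G$.

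Hence $W_x=\Delta'P_x$ has index $\ell^j$ in $P_Z$. It defines a connected étale cover of $Z^{\rm reg}$ of degree $\ell^j$. Since $P_x\subset W_x$, this cover has a $K$-point above $x$.

The group $W_x$ is topologically generated by $\Delta'$ and lifts of $g_1,\dots,g_\nu$ to $P_Z$. Modulo $\Delta'$, each $g_i$ has $\ell^j$ lifts. So at most $\ell^{j\nu}$ subgroups $W_x$ occur.

Apply Theorem 6 to each of the corresponding covers, with $T_Z$ in place of $T$. We obtain a hypersurface $H_Z$ that contains $Z^{\rm sing}$ and $\mathcal A\cap Z$ but not $Z$, with
$$\deg H_Z\le2T_Z^2+\ell^{j(\nu+5)}\le T_Z^{\,b}.$$
Here $b\geq 3$ depends only on $m$ and $\nu$.

**Step 4: iteration.** For every other positive-dimensional $Z$, take $H_Z$ from Theorem 6(a). If a point of $\mathcal A$ lies in $Z\setminus H_Z$, then $Z$ has finite monodromy, by construction. Lemma 4.1 therefore covers $\mathcal A$ by such subvarieties, of total degree bounded by a fixed power of $T$. Taking closures in $X$ and summing over the strata proves the theorem. ∎

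## 6. Proofs of Theorems 2 and 3

We first prove a version that is also uniform in $X$.

**Proposition 6.1.** *There is $\kappa_0=\kappa_0(m,r)$ with the following property. Let $T\ge\ell^{2r^2}$, let $X\subset\mathbb A^m_{\mathbb Q}$ be a closed subvariety of degree at most $T$, and let $\rho:\pi_1^{\text{ét}}(X)\to\mathrm{GL}_r(\mathbb Z_\ell)$ be continuous. Then there is a family of closed subvarieties, of total degree at most $T^{\kappa_0}$, such that each $x\in X(T)$ is a smooth point of a member $Z$ with $[G_Z:G_x]\le T^{\kappa_0}$.*

*Proof.* Let $\Gamma\subset\mathrm{GL}_r(\mathbb Z_\ell)$ be the kernel of reduction modulo $\ell^2$. Its index is at most $T$. It is a uniform pro-$\ell$ group of dimension $r^2$, so each of its closed subgroups is topologically generated by $r^2$ elements [DDMS, Theorems 3.8 and 5.2].

A closed subgroup of $\Gamma$ therefore has at most $\ell^{r^2}$ open subgroups of index $\ell$. By induction, it has at most $\ell^{jr^2}$ open subgroups of index $\ell^j$.

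Let $Z\subset X$ be a closed subvariety of positive dimension. Put $t=T_Z$ and $P=G_Z\cap\Gamma$. Choose $j$ with $t^{2c}\le\ell^j\le t^{2c+1}$. Each open subgroup $W\subset P$ of index $\ell^j$ defines a connected étale cover $f_W:Y_W\to Z^{\rm reg}$. Its degree $[G_Z:W]$ lies between $t^{2c}$ and $t^{2c+2}$.

Apply Theorem 6 with $t^2$ in place of $T$. We obtain a hypersurface $H_Z\not\supset Z$ that contains $Z^{\rm sing}$ and all the sets $\Sigma(f_W,t^2)$. Its degree is at most $t^b$, where $b$ depends only on $m$ and $r$.

Suppose $x\in Z^{\rm reg}(T)$ and $[G_Z:G_x]\ge t^{2c+2}$, the index being possibly infinite. Then
$$[P:P\cap G_x]\ge t^{2c+1}\ge\ell^j.$$
Since $P$ is pro-$\ell$, the subgroup $P\cap G_x$ lies in an open subgroup $W$ of index exactly $\ell^j$ in $P$. The $G_x$-orbit of the identity coset in $G_Z/W$ has at most $[G_x:P\cap G_x]\le T$ elements. So $Y_W$ has a point above $x$ of degree at most $T^2$ over $\mathbb Q$. Hence $x\in H_Z$.

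Thus every point of $X(T)$ in $Z\setminus H_Z$ is smooth on $Z$ and satisfies $[G_Z:G_x]<T_Z^{2c+2}$. If $\dim Z=0$, then $G_Z=G_x$. Lemma 4.1 completes the proof. ∎

**Proof of Theorem 2.** Apply Proposition 6.1 to the strata in (2.3), with $m=n+2$ and with $T$ replaced by a suitable constant multiple. Take closures in $X$. This does not change the groups $G_Z$, because the fundamental group of a dense open subset of a smooth variety surjects onto that of the variety.

For the last assertion, the points in question lie on members $Z\neq X$ of the family. Each such $Z$ lies on a hypersurface of degree at most $\deg Z$ not containing $X$. ∎

**Proof of Theorem 3.** We may assume that the class contains a point $x_0\in X(T)$. Let $X_0,X_1\subset\mathbb A^{n+2}$ be strata with $x_0\in X_0$, and let $\xi\in X_0$ be the closed point underlying $x_0$.

The scheme $X_1\times_{\mathbb Q}\xi\subset\mathbb A^{2n+4}$ has at most $T$ irreducible components, each of degree $O(T)$. For $x\in X(T)$ lying on $X_1$, the point $(x,x_0)$ has degree at most $T^2$ and height $O(T)$.

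Apply Proposition 6.1 to each component, with parameter $O(T^2)$ and with the representation $\mathrm{pr}_1^*\rho\oplus\mathrm{pr}_2^*\rho$. We obtain a family of total degree at most $CT^\kappa$. Each $(x,x_0)$ is a smooth point of a member $Z$ for which $G_{(x,x_0)}$ is open in $G_Z$.

Suppose $x\sim x_0$. Then $\operatorname{tr}g=\operatorname{tr}g'$ for all $(g,g')$ in an open subgroup of $G_{(x,x_0)}$. That subgroup is also open in $G_Z$.

The geometric component of $Z$ through $(x,x_0)$ has the form $Z'\times\{x_0\}$. If $M$ is the geometric monodromy group of $\rho$ on $Z'^{\rm reg}$, then $M\times\{1\}\subset G_Z$. So every element of some open subgroup of $M$ has trace $r$. The same holds for all powers of such an element, so it is unipotent.

The closures of these $Z'$, as $X_1$ runs over the strata, are the required subvarieties. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 4.** Fix $\ell$. Enlarge $S$ so that it contains the primes above $\ell$ and $\pi$ extends to a smooth projective family over $\mathcal X$. For an integral point $x$, the representation $H^i(\mathcal Y_{\bar x},\mathbb Q_\ell)$ is unramified outside $S$. By the Weil conjectures it is pure of weight $i$, and its Frobenius characteristic polynomials have integer coefficients.

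Faltings's lemma [LV, Lemma 2.3] states that there are only finitely many semisimple representations of given dimension with these properties. So the integral points lie in finitely many classes for $\sim$.

By Theorem 3, those of height at most $B$ lie on $O((\log B)^\kappa)$ subvarieties with virtually unipotent monodromy, where $\kappa$ depends only on $\dim X$ and $r$. The monodromy of a smooth projective family over a smooth base is semisimple [De, 4.2.6]. So the monodromy of each of these subvarieties is finite. By the theorem of the fixed part [De, §4.1], the period map is constant on each.

For hypersurfaces, take $X$ to be the complement of the discriminant in the projective space of forms. By the infinitesimal Torelli theorem, an irreducible subvariety with constant period map lies in a single $\mathrm{PGL}_{n+1}$-orbit; see [ELV, §3]. ∎

**Proof of Corollary 5.** Apply Theorem 2 to $R^2\pi_*\mathbb Z_\ell(1)$ modulo torsion, where $\pi:\mathcal Y\to X$ is the family. It suffices to show that the Picard number does not jump when $G_x$ is open in $G_X$. We recall André's argument [An].

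A divisor class on $\mathcal Y_{\bar x}$ is fixed by an open subgroup of $G_x$. It is therefore fixed by a finite-index subgroup of the topological monodromy group, and becomes invariant after a finite étale base change.

By the theorem of the fixed part and the semisimplicity of polarizable Hodge structures, it is the restriction of a rational Hodge class on a smooth compactification of the total space. That class is a rational divisor class by the Lefschetz $(1,1)$ theorem. Thus specialization is surjective on Néron–Severi groups tensored with $\mathbb Q$.

Finally, a nonzero polynomial of degree $\delta$ has at most $\delta(2B+1)^{n-1}$ zeros in $\mathbb Z^n\cap[-B,B]^n$. Taking $T=O(\log B)$ gives the last assertion. ∎
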